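\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcol}[introthm]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
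\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\ns}[1]{{}^*#1}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title[Elementary equivalence and orbit equivalence]{Elementary equivalence and orbit equivalence for rigid actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first-order theory of a group measure space factor can remember the orbit equivalence relation. Consider free ergodic actions of two groups, each of which is hyperbolic or has the Haagerup property. Suppose that one action is rigid in the sense of Popa and has a computable, or just arithmetical, description. If the crossed products are elementarily equivalent, then the actions are stably orbit equivalent, and they are orbit equivalent when some $\ell^2$-Betti number is finite and nonzero. In particular, the factors $L(\Z^2 \rtimes \Gamma)$, for finitely generated nonamenable $\Gamma \leq \SL_2(\Z)$, have isomorphic ultrapowers only when they are isomorphic. The proof shows that an isomorphism of the ultrapowers induces an automorphism of an ultrapower of arithmetic, and uses this automorphism to recover the Cartan subalgebra and the orbits.
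\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Two tracial von Neumann algebras are elementarily equivalent, written $M \equiv N$, if all first-order sentences take the same values in them. By the Keisler--Shelah theorem \cite[Theorem 5.7]{BBHU08}, this happens exactly when $M^{\cU} \cong N^{\cU}$ for some ultrafilter $\cU$. Gao and Jekel \cite{GJ24} reduced classification up to elementary equivalence to the case of factors. They also observed that the study of theories of $\mathrm{II}_1$ factors has been retracing the history of classification up to isomorphism. Property Gamma came first \cite{FHS14}, then McDuff's continuum of factors \cite{BCI17}, and then distinct theories of full factors \cite{CIKE23}. More recently, Peterson \cite{Pet26} brought deformation/rigidity arguments into ultraproducts, separated free group factors from property (T) factors, and proved Bass--Serre rigidity for certain free products. Alekseev and Thom \cite{AT26} and Ando and Goldbring \cite{AG26} showed that matrix ultraproducts have continuum many theories.

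The turning point in the classification up to isomorphism was Popa's theorem \cite{Pop06a} that factors such as $L(\Z^2 \rtimes \SL_2(\Z))$ remember the orbit equivalence relations from which they are built. It made Gaboriau's $\ell^2$-Betti numbers \cite{Gab02} into invariants of these factors. The purpose of this paper is to obtain the same conclusion from elementary equivalence.

There are reasons to doubt that a theory could remember so much. Every $\mathrm{II}_1$ factor shares its theory with continuum many separable factors \cite{FHS14}, and its ultrapowers have no Cartan subalgebras \cite{Pop83}. An isomorphism $M^{\cU} \to N^{\cU}$ need not take $M$ anywhere near $N$, and it need not be induced by maps between the coordinates. Moreover, the assertion that given transformations generate an equivalence relation involves words of unbounded length, so it is not visibly first-order.

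\subsection{Results}

All actions preserve the measure on a standard probability space. Let $\cC$ be the class of countably infinite groups that are hyperbolic or have the Haagerup property. A \emph{$\cC$-relation} is an amplification of the orbit equivalence relation of a free ergodic action of a group in $\cC$. A \emph{$\cC$-factor} is the von Neumann algebra $L(\cS)$ of a $\cC$-relation $\cS$. We write $\cR^t$ for the amplification of $\cR$ by $t > 0$, and $\cF(\cR) = \{t: \cR^t \cong \cR\}$ for its fundamental group.

An action $\Gamma \curvearrowright (X,\mu)$ is \emph{rigid} if the inclusion $L^\infty(X) \subseteq L^\infty(X) \rtimes \Gamma$ has relative property (T) \cite{Pop06a}. We call it \emph{arithmetical} if there are generators $(\gamma_i)_{i \in \N}$ of $\Gamma$ and sets $(E_i)_{i \in \N}$ generating the Borel $\sigma$-algebra such that the relation
\[
\mu(g_1 E_{i_1} \cap \dots \cap g_k E_{i_k}) < q
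\]
is first-order definable in $(\N,+,\cdot)$. Here the $g_l$ are words in the generators, $q$ is rational, and finite objects are coded by integers in the usual way. The condition holds whenever some algorithm approximates these measures to any prescribed accuracy. For example, it holds for every finitely generated group of automorphisms of a torus.

\begin{introthm} \label{introthm: main}
Let $\cR$ be the orbit equivalence relation of a free, ergodic, rigid, arithmetical action of a group $\Gamma \in \cC$. Let $\cS$ be any $\cC$-relation. Then $L(\cR) \equiv L(\cS)$ if and only if $\cS \cong \cR^t$ for some $t$ in the closure of $\cF(\cR)$ in $(0,\infty)$.

In particular, if some $\ell^2$-Betti number of $\Gamma$ is finite and nonzero, then
\[
L(\cR) \equiv L(\cS) \iff L(\cR) \cong L(\cS) \iff \cR \cong \cS.
\]
\end{introthm}

The relation $\cS$ is not assumed to be rigid or arithmetical. The hypothesis that $\cR$ comes from an arithmetical action cannot simply be removed; see Remark \ref{rmk: hypotheses}. For Popa's original examples, the theorem reads as follows.

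\begin{introcol} \label{introcol: SL2}
Let $\Gamma, \Lambda \leq \SL_2(\Z)$ be finitely generated and nonamenable, and let $t > 0$. Then $L(\Z^2 \rtimes \Gamma) \equiv L(\Z^2 \rtimes \Lambda)^t$ if and only if these factors are isomorphic. In that case $\beta_1^{(2)}(\Lambda) = t \beta_1^{(2)}(\Gamma)$.
\end{introcol}

Thus the factors $L(\Z^2 \rtimes F_n)$, $2 \leq n < \infty$, have pairwise distinct theories, however the free groups $F_n$ are embedded in $\SL_2(\Z)$. Also, the first-order fundamental group $\{t: M^t \equiv M\}$ of \cite{GH17} is trivial for $M = L(\Z^2 \rtimes \SL_2(\Z))$. The earlier examples of this phenomenon are elementarily equivalent to matrix ultraproducts \cite{AG26,AT26}. Together with the work of Monod and Shalom \cite{MS06}, Theorem \ref{introthm: main} can recover the action itself.

\begin{introcol} \label{introcol: conjugacy}
Let $\Gamma_1, \Gamma_2 \leq \SL_2(\Z)$ be nonabelian free groups of finite rank. Let $\Gamma = \Gamma_1 \times \Gamma_2$ act on the torus $\T^4$ dual to $\Z^2 \otimes \Z^2$. Let $\Lambda \curvearrowright Y$ be a free ergodic action of a group in $\cC$, and assume that $\Lambda \cong \Gamma$ or that this action is mildly mixing. If $L^\infty(\T^4) \rtimes \Gamma \equiv L^\infty(Y) \rtimes \Lambda$, then the two actions are conjugate through an isomorphism $\Gamma \cong \Lambda$.
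\end{introcol}

On the way to Theorem \ref{introthm: main}, we show that the ultrapower of the Cartan subalgebra is determined by the ambient ultrapower, even though it is not regular there. From now on, $\cU$ is a countably incomplete ultrafilter on a set $J$. This loses nothing, since we can always pass to a further ultrapower.

\begin{introthm} \label{introthm: Cartan}
Let $\cR$ and $\cS$ be as in Theorem \ref{introthm: main}. Let $A \subseteq M = L(\cR)$ and $B \subseteq N = L(\cS)$ be the canonical Cartan subalgebras. For every isomorphism $\theta: M^{\cU} \to N^{\cU}$, there is a unitary $w \in N^{\cU}$ with $w \theta(A^{\cU}) w^* = B^{\cU}$.
\end{introthm}

The main tool is a result that needs no rigidity assumption on either factor. Let $\ns{\N}$ be the ultrapower of the semiring $\N$. An \emph{internal partition of unity of size $k = (k_j) \in \ns{\N}$} in $M^{\cU}$ is given by projections $(p_{j,i})_{i < k_j}$ in $M$ with sum $1$ for each $j$. For an \emph{internal} subset $S = \prod_{\cU} S_j$ of $[0,k)$, let $p(S) \in M^{\cU}$ be the projection represented by $(\sum_{i \in S_j} p_{j,i})_j$.

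\begin{introthm} \label{introthm: arithmetic}
Let $M$ and $N$ be $\cC$-factors, and let $\theta: M^{\cU} \to N^{\cU}$ be an isomorphism. There is an automorphism $\sigma$ of $(\ns{\N},+,\cdot)$ with the following property. For each internal partition of unity $p$ of size $k$ in $M^{\cU}$, there is an internal partition of unity $p'$ of size $\sigma(k)$ in $N^{\cU}$ such that
\[
\theta(p(S)) = p'(\sigma(S)) \quad \text{for every internal } S \subseteq [0,k).
\]
\end{introthm}

To prove this, we use eleven unitaries to define inside $M^{\cU}$ a discrete group that carries a long initial segment of arithmetic. Its image under $\theta$ is an ultraproduct of countable structures, and a deformation/rigidity argument forces those structures to be finite. An arithmetical description of the action is then preserved by $\sigma$. Hence each nonstandard finite piece of the action is carried to a piece of \emph{the same} action inside $N^{\cU}$. Rigidity makes these pieces agree with one another in each coordinate, and they assemble into an orbit equivalence.

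Several ingredients come from earlier work. For matrix ultraproducts, Alekseev and Thom \cite{AT26} proved that isomorphisms preserve internal subalgebras and, up to conjugacy, the diagonal. They used the internality theorem of \cite{ALT26} and stability of abelian groups. Ando and Goldbring \cite{AG26} defined discrete groups in matrix ultraproducts using spectral gap, bicommutants, and a multiplicative unitary. Lemma \ref{lem: definability} uses the same device, which is a form of the linearity test of \cite{BLR93}. Finiteness of the coordinate groups is automatic for matrices, but in a $\mathrm{II}_1$ factor it has to be proved. Interpreting arithmetic in order to describe a structure by first-order sentences is a familiar method in group theory \cite{Nie07}. The comparison of the two maximal abelian subalgebras in \S \ref{subsec: Cartan} follows Popa's strategy in \cite{Pop06a}.

\subsection{Notation}

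Apart from ultraproducts, all von Neumann algebras have separable predual. We use the following conventions.
\begin{itemize}
\item $(N)_1$, $U(N)$, and $\Proj(N)$ are the unit ball, the unitaries, and the projections of $N$. Distances are taken in $\norm{\cdot}_2$.
\item $\E_D$ is the trace-preserving conditional expectation onto $D$, and $\cN_N(D)$ is the normalizer of $D$.
\item A \emph{Markov map} is a unital, completely positive, trace-preserving map $N \to N$. Its fixed points form a von Neumann subalgebra.
\item Boolean homomorphisms are unital, and $\F_2$ is the field with two elements.
\item The norm of a measure is its total variation norm.
\item Limits in $j$ are taken along $\cU$, and ``for almost every $j$'' means on a set in $\cU$. We write $[x_j]$ for the element of a tracial ultraproduct represented by $(x_j)$. We fix numbers $\epsilon_j > 0$ with $\epsilon_j \to 0$.
\end{itemize}
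We often use the following \emph{averaging argument}. Suppose that $\pi, \pi': K \to U(N)$ are group homomorphisms, $x \in (N)_1$, and $\norm{\pi'(a) x \pi(a)^* - x}_2 \leq \epsilon$ for all $a \in K$. Let $y$ be the element of least $2$-norm in the closed convex hull of the $\pi'(a) x \pi(a)^*$. Then $y \in (N)_1$, $\norm{y - x}_2 \leq \epsilon$, and $y \pi(a) = \pi'(a) y$ for all $a$.

\subsection{Organization}

The paper proceeds in four steps.
\begin{itemize}
\item \S \ref{sec: internal} contains lifting results for ultrapowers and two lemmas on deformations.
\item \S \ref{sec: arithmetic} proves Theorem \ref{introthm: arithmetic}.
\item \S \ref{sec: rigidity} applies it to rigid actions and proves Theorems \ref{introthm: Cartan} and \ref{introthm: main}.
\item \S \ref{sec: examples} proves the corollaries and gives an application to direct integrals.
\end{itemize}

\section{Internal maps and deformations} \label{sec: internal}

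\subsection{Internal maps and lifting}

Let $N$ be a $\mathrm{II}_1$ factor. For sets $V_j$, let $\prod_{\cU} V_j$ be the set-theoretic ultraproduct, and write $\ns{V}$ when all the $V_j$ equal $V$. A map $f: \prod_{\cU} V_j \to (N^{\cU})_1$ is \emph{internal} if $f(v) = [f_j(v_j)]$ for some maps $f_j: V_j \to (N)_1$, which we call a \emph{lift} of $f$.

An identity or estimate that holds at all points of an ultraproduct holds uniformly in the coordinates, up to an error tending to zero. To see this, choose a nearly worst point in each coordinate. We refer to this principle as \emph{uniformity}. For instance, a lift of an internal group homomorphism satisfies $\sup_{g,h} \norm{f_j(gh) - f_j(g)f_j(h)}_2 \to 0$. Uniformity and averaging also give the usual identity $(\prod_{\cU} D_j)' \cap N^{\cU} = \prod_{\cU} (D_j' \cap N)$. In particular, ultraproducts of maximal abelian subalgebras are maximal abelian.

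\begin{lemma} \label{lem: internal} ~
\begin{enumerate}[(1)]
\item A uniform limit of internal maps is internal.
\item Let $\psi(x) \geq 0$ be a formula with parameters in $N^{\cU}$, and let $Z \subseteq (N^{\cU})_1$ be its zero set. Suppose that distinct points of $Z$ have distance $\sqrt{2}$, and that $\dist(x,Z) \leq 4 \psi(x)^{1/2}$ on $(N^{\cU})_1$. Then there are countable sets $V_j \subseteq (N)_1$ such that $(v_j) \mapsto [v_j]$ is a bijection $\prod_{\cU} V_j \to Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(f_j^l)_j$ lift an internal map within $2^{-l}$ of $f$. For each $l$, the uniform distance between $f_j^l$ and $f_j^{l+1}$ is at most $2^{1-l}$ for almost every $j$. Let $k(j) \leq 1/\epsilon_j$ be the largest integer such that this holds for all $l < k(j)$. Then $k(j) \to \infty$, and $(f_j^{k(j)})_j$ lifts $f$.

(2) Choose representatives of the parameters, giving formulas $\psi_j$ on $N$. Let $T_j = \{x \in (N)_1: \psi_j(x) < 10^{-4}\}$. By {\L}o{\'s}'s theorem, any $[x_j]$ with $x_j \in T_j$ is within $1/25$ of $Z$. By uniformity, for almost every $j$, each distance in $T_j$ is less than $1/4$ or greater than $1$. Thus $T_j$ splits into clusters, of which there are countably many by separability. In each cluster choose a point minimizing $\psi_j$ up to $\epsilon_j$, and let $V_j$ consist of these points.

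If $v_j \in V_j$, then $[v_j]$ is within $1/20$ of some $[z_j] \in Z$. For almost every $j$, the points $v_j$ and $z_j$ lie in the same cluster. Hence $\psi_j(v_j) \leq \psi_j(z_j) + \epsilon_j \to 0$, and $[v_j] \in Z$. Conversely, each point of $Z$ is within $1/4$ of such a point $[v_j]$, so it equals that point. Injectivity follows because $V_j$ is $1$-separated.
\end{proof}

Identify $N$ with the corner $N \otimes e_{11}$ of $N_\infty = N \overline{\otimes} B(\ell^2)$, and extend its trace to $N_\infty$. If $p_j \in \Proj(N_\infty)$ and $\norm{p_j - 1_N}_2 \to 0$, then $\prod_{\cU} p_j N_\infty p_j$ is canonically identified with $N^{\cU}$.

\begin{lemma} \label{lem: lifting}
Let $G_j$ be countable amenable groups, and let $\pi: \prod_{\cU} G_j \to U(N^{\cU})$ be an internal homomorphism.
\begin{enumerate}[(1)]
\item There are $p_j$ as above such that $\pi$ lifts to homomorphisms $\pi_j: G_j \to U(p_j N_\infty p_j)$.
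\item If each $G_j$ is finite or abelian, we can take $p_j = 1_N$.
\item If $\cB_j$ are countable Boolean algebras, then each internal Boolean homomorphism $\Theta: \prod_{\cU} \cB_j \to \Proj(N^{\cU})$ lifts to Boolean homomorphisms $\cB_j \to \Proj(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the stability theorem of De Chiffre, Ozawa, and Thom \cite[Theorem 3.2]{DOT19}. It states that if $G$ is countable and amenable and $f: G \to U(N)$ satisfies $\norm{f(gh) - f(g)f(h)}_2 \leq \epsilon$ for all $g,h$, then there are a representation $\pi: G \to U(pN_\infty p)$ and a partial isometry $v \in pN_\infty 1_N$ such that
\[
\sup_g \norm{f(g) - v^*\pi(g)v}_2, \qquad \norm{p - vv^*}_2, \qquad \norm{1_N - v^*v}_2
\]
are bounded by a universal multiple of $\epsilon$. Apply this to a unitary-valued lift of the given homomorphism. Then conjugate by an extension of $v^*$ to a partial isometry with initial projection $p$.

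(2) In these cases the relative commutant of $\pi_j(G_j)$ is diffuse. We can therefore cut down to an invariant projection whose trace is the minimum of $1$ and the trace of $p_j$. Move it under $1_N$ by a partial isometry that tends to $1_N$ in $2$-norm, and put the trivial representation on the complement.

(3) Apply (2) to $1 - 2\Theta$, with symmetric difference as the group operation. We obtain a lift $(\rho_j)$ of $\Theta$ given by spectral measures on the spaces of additive maps $\chi: \cB_j \to \F_2$. Here $\rho_j(E)$ is the spectral projection of $\{\chi(E) = 1\}$.

Now argue as in the long code test of \cite{BGS98}. If $\chi$ is not multiplicative, the bilinear form $\chi(E \cap E') - \chi(E)\chi(E')$ is nonzero on every sufficiently large finite subalgebra. It then equals $1$ on at least a quarter of the pairs in that subalgebra. So the spectral projection of the set of nonmultiplicative $\chi$ has trace at most
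\[
4 \sup_{E,E'} \norm{\rho_j(E \cap E') - \rho_j(E)\rho_j(E')}_2^2 \longrightarrow 0.
\]
The trace of the spectral projection of $\{\chi(1) = 0\}$ also tends to zero. Move all this exceptional mass to a single Boolean homomorphism $\cB_j \to \F_2$.
\end{proof}

\subsection{Deformations and couplings}

We write $D \prec B$ for Popa's intertwining relation inside $N$. Since $\cC$ is closed under products with finite groups, a $\cC$-factor has the form $N = p(L^\infty(Y) \rtimes \Lambda)p$ with $\Lambda \in \cC$ and $p \in L^\infty(Y)$. Its canonical Cartan subalgebra is $B = L^\infty(Y)p$.

\begin{fact} \label{fact: background}
Let $B \subseteq N$ be as above, and let $r \in N$ be a nonzero projection.
\begin{enumerate}[(1)]
\item If $\cG \leq U(rNr)$ and $\cG'' \not\prec B$, then there are $g_n \in \cG$ with $\norm{\E_B(a g_n b)}_2 \to 0$ for all $a, b \in N$ \cite[\S 2]{Pop06b}. A type $\mathrm{II}_1$ algebra never intertwines into the abelian algebra $B$.
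\item If $D \subseteq N$ is maximal abelian, $r \in D$, and $Dr \prec B$, then there is a nonzero partial isometry $v$ with $v^*v \in Dr$, $vv^* \in B$, and $vDv^* = Bvv^*$ \cite[Theorem A.1]{Pop06a}.
\item If $\Lambda$ is hyperbolic and $D \subseteq rNr$ is amenable, then $D \prec B$ or $\cN_{rNr}(D)''$ is amenable \cite[Theorem 1.4]{PV14}.
\item If $D \subseteq N$ is maximal abelian and $u \in U(N)$, then $\dist(u,\cN_N(D))$ is at most a universal multiple of $\sup_{a \in (D)_1} \norm{a - \E_{uDu^*}(a)}_2$ \cite[Theorem 6.2]{PSS04}. Hence, for maximal abelian $D_j$, a unitary normalizing $\prod_{\cU} D_j$ has representatives in $\cN_N(D_j)$.
\end{enumerate}
\end{fact}

The assumption $\Lambda \in \cC$ enters our arguments only through the next lemma.

\begin{lemma} \label{lem: deformation}
Let $N$ be a $\cC$-factor, and let $D \subseteq rNr$ be amenable with $D \not\prec B$. Let $K$ be a finite subset of $\cN_{rNr}(D)'' \oplus (1-r)N(1-r)$, and let $\epsilon > 0$. Then there is a Markov map $\phi$ on $N$ such that $\norm{\phi(x) - x}_2 \leq \epsilon$ for $x \in K$, and
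\[
\inf_{g \in \cG} \norm{\phi(g)}_2 = 0 \quad \text{whenever } \cG \leq U(rNr) \text{ and } \cG'' \not\prec B.
\]
\end{lemma}

\begin{proof}
For such a group $\cG$, take $g_n$ from Fact \ref{fact: background} (1). Each Fourier coefficient of $g_n$ tends to zero in $2$-norm, and $g_n \to 0$ weakly.

If $\Lambda$ has the Haagerup property, let $\phi$ be the Fourier multiplier of a normalized positive definite function in $c_0(\Lambda)$ that is close to $1$ on a large finite set. If $\Lambda$ is hyperbolic, then $\cN_{rNr}(D)''$ is hyperfinite by Fact \ref{fact: background} (3) and \cite{Con76}. Take a large finite-dimensional subalgebra $P$ of it, and let $\phi$ be the expectation onto $P \oplus (1-r)N(1-r)$. In either case $\norm{\phi(g_n)}_2 \to 0$.
\end{proof}

The following is a version of \cite[Lemma 2.1]{Ioa10} for unitaries that normalize only approximately.

\begin{lemma} \label{lem: coupling}
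Let $K_0 \leq K$ be countable abelian groups, and let $\alpha: K_0 \to K$ be a homomorphism. Let $\rho_1, \rho_2: K \to U(N)$ be homomorphisms, and let $\phi$ be a Markov map. There is a probability measure $\nu$ on $\widehat{K} \times \widehat{K}$ with
\[
\widehat{\nu}(a,b) = \tau(\phi(\rho_1(a))\rho_2(b)).
\]
Suppose that $\epsilon \leq 1$ and that $u \in U(N)$ satisfies
\[
\norm{\phi(u) - u}_2 \leq \epsilon, \qquad \norm{u\rho_i(a)u^* - \rho_i(\alpha a)}_2 \leq \epsilon \quad (a \in K_0,\ i = 1,2).
\]
Then the measures on $\widehat{K}_0 \times \widehat{K}_0$ with Fourier transforms $\widehat{\nu}(a,b)$ and $\widehat{\nu}(\alpha a,\alpha b)$ differ by at most $11\sqrt{\epsilon}$.
\end{lemma}

\begin{proof}
Let $\xi$ be the cyclic vector in the bimodule of $\phi$, so that $\langle a\xi b,\xi\rangle = \tau(\phi(a)b)$. Then $\norm{a\xi} = \norm{\xi a} = \norm{a}_2$ and $\norm{u\xi u^* - \xi} \leq \sqrt{2\epsilon}$. The measure $\nu$ is the spectral measure of $\xi$ for the commuting left and right actions of $K$.

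By averaging, choose contractions $y_i$ with $\norm{y_i - u}_2 \leq \epsilon$ and $y_i\rho_i(a) = \rho_i(\alpha a)y_i$ for $a \in K_0$. Put $\zeta = y_1\xi y_2^*$ and $\zeta' = y_1^*\zeta y_2$. Then $\norm{\zeta - \xi} \leq 2\epsilon + \sqrt{2\epsilon}$ and $\norm{\zeta' - \xi} \leq 4\epsilon$. Moreover,
\[
\langle \rho_1(\alpha a)\zeta\rho_2(\alpha b),\zeta\rangle = \langle \rho_1(a)\xi\rho_2(b),\zeta'\rangle \qquad (a, b \in K_0).
\]
The spectral measure of a pair of vectors has norm at most the product of their norms. So the two measures differ by at most $2\norm{\zeta - \xi} + \norm{\zeta' - \xi} \leq 11\sqrt{\epsilon}$.
\end{proof}

We also apply this lemma to Boolean homomorphisms $\rho_i$, by passing to $1 - 2\rho_i$. In that case $\nu$ lives on the square of the Stone space, and $\nu(E \times E') = \tau(\phi(\rho_1(E))\rho_2(E'))$.

\section{Isomorphisms of ultrapowers and arithmetic} \label{sec: arithmetic}

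\subsection{Infinite Pauli systems}

Let $W = \F_2[t,t^{-1}]^2$, with the bilinear pairing $\langle\cdot,\cdot\rangle$ for which the vectors $(t^a,0)$ and $(0,t^a)$, $a \in \Z$, are orthonormal. Put $e = (1,0)$ and
\[
s_1(a,b) = (ta,b), \qquad s_2(a,b) = (b,a), \qquad s_3(a,b) = (a+b,b).
\]
The group $G_0$ generated by $s_1,s_2,s_3$ contains all elementary matrices. It therefore contains $\SL_2(\F_2[t,t^{-1}])$, because the ring is Euclidean. Shalom proved that $(R^2 \rtimes \SL_2(R),R^2)$ has relative property (T) for every finitely generated commutative ring $R$ \cite[Theorem 3.4]{Sha99}. Since $W$ is normal in $W \rtimes G_0$, there is consequently a constant $\kappa$ such that, in every unitary representation of $W \rtimes G_0$,
\begin{equation} \label{eq: relative T}
\norm{\xi - P\xi} \leq \kappa \max_{g \in \{s_1,s_2,s_3,e\}} \norm{g\xi - \xi}.
\end{equation}
Here $P$ is the projection onto the $W$-invariant vectors.

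\begin{prop} \label{prop: no Pauli}
Let $N$ be a $\cC$-factor. There do not exist an internal homomorphism $z: \ns{W} \to U(N^{\cU})$ and unitaries $y_1,y_2,y_3,h,f \in N^{\cU}$ such that, with $x(w) = hz(w)h^*$, the following hold for all $v, w \in \ns{W}$:
\begin{enumerate}[(i)]
\item $z(v)x(w) = (-1)^{\langle v,w\rangle}x(w)z(v)$.
\item $y_i z(w) y_i^* = z(s_i w)$ for $i = 1,2,3$.
\item $fz(w)f^*$ and $fx(w)f^*$ commute with $y_1,y_2,y_3$, $h$, and $z(v)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that they exist. Let $G$ be the Pauli group of $W$, consisting of the formal products $\pm z(v)x(w)$ with $v, w \in W$, multiplied according to (i). It is locally finite. The given unitaries and their conjugates by $f$ define an internal homomorphism on $\ns{(G \times G)}$. By Lemma \ref{lem: lifting} (1), this lifts to representations of $G \times G$ in amplifications $N_j$ of $N$. Cutting down slightly, we may assume that both central elements $-1$ act as $-1$. The two copies of $G$ then generate commuting hyperfinite $\mathrm{II}_1$ factors $R_j$ and $\widetilde{R}_j$ in the $\cC$-factor $N_j$. Let $\pi_j$ be the representation of the first copy, and let $z_j$ be the resulting lift of $z$.

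By (iii), uniformity, and averaging, the elements $y_1,y_2,y_3,h,z(e)$ have representatives in $\widetilde{R}_j' \cap N_j$. Apply Lemma \ref{lem: deformation} with $D = \widetilde{R}_j$ and $r = 1$. We obtain Markov maps $\phi_j$ whose ultraproduct $\phi$ fixes these five elements, and $g_j \in G$ with
\begin{equation} \label{eq: escape}
\norm{\phi_j(\pi_j(g_j))}_2 \leq 1/2.
\end{equation}

Let $m_j$ be the probability measure on $\widehat{W}$ with $\widehat{m}_j(w) = \tau(\phi_j(z_j(w))z_j(w))$. It is the image under multiplication of the measure in Lemma \ref{lem: coupling}. That lemma and (ii) give $\norm{(s_i)_* m_j - m_j} \to 0$. Also $\widehat{m}_j(e) \to 1$. Choose a $G_0$-quasi-invariant probability measure $\overline{m}_j \gg m_j$, and apply \eqref{eq: relative T} to the vector $(dm_j/d\overline{m}_j)^{1/2}$ in $L^2(\widehat{W},\overline{m}_j)$. The $W$-invariant vectors are those supported at the trivial character, so $m_j(\{1\}) \to 1$.

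It follows that $\widehat{m}_j \to 1$ uniformly on $W$. Thus $\phi$ fixes $z(w)$ for every $w \in \ns{W}$. Since it also fixes $h$, it fixes every $\pm z(v)x(w)$. This contradicts \eqref{eq: escape}.
\end{proof}

\subsection{Frames}

On $\F_2^d$, with its standard basis $e_0,\dots,e_{d-1}$ and standard pairing, define three bilinear products by
\[
\beta_\wedge(e_a,e_b) = \delta_{ab}e_a, \qquad \beta_+(e_a,e_b) = e_{a+b}, \qquad \beta_\times(e_a,e_b) = e_{ab},
\]
where $e_c = 0$ for $c \geq d$. The first product makes $\F_2^d$ the Boolean algebra of subsets of $\{0,\dots,d-1\}$. The other two give truncated addition and multiplication on its atoms.

Let $V_n = (\F_2[t]/(t^n-1))^2$. Identify it with $\F_2^{2n}$ by putting $e_a = (t^a,0)$ and $e_{n+a} = (0,t^a)$ for $a < n$. We regard $V_n$ as a first-order structure with addition, the pairing, the three products, the maps $s_1,s_2,s_3$, and the constant $e$.

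\begin{defn}
A \emph{frame of size $n$} in a $\mathrm{II}_1$ factor $M$ is a unital embedding of $B(\ell^2 V_n)^{\otimes 3}$ in $M$. We denote the first tensor factor by $Q$. It contains the operators
\[
\sZ(v)\delta_a = (-1)^{\langle v,a\rangle}\delta_a, \qquad \sX(v)\delta_a = \delta_{a+v}.
\]
The \emph{marked unitaries} of the frame are the following eleven elements:
\begin{itemize}
\item $\sZ(e)$, the Fourier transform $H \in Q$, and the permutation matrices $y_1,y_2,y_3 \in Q$ of the inverse transposes of $s_1,s_2,s_3$.
\item The flips $\Sigma_2$ and $\Sigma_3$ that exchange the first tensor factor with the second and the third.
\item The unitary $C: \delta_a \otimes \delta_b \mapsto \delta_a \otimes \delta_{a+b}$ on the first two factors.
\item For each of the three products $\beta$, the diagonal unitary $T_\beta$ that multiplies $\delta_a \otimes \delta_b \otimes \delta_c$ by $(-1)^{\langle \beta(a,b),c\rangle}$.
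\end{itemize}
\end{defn}

The marked unitaries implement all the structure of $V_n$ on $\sZ(V_n)$. Writing $(g,h) = ghg^{-1}h^{-1}$ for the commutator of unitaries, we have
\begin{equation} \label{eq: operations}
\begin{gathered}
\sZ(v+w) = \sZ(v)\sZ(w), \qquad \sX(v) = H\sZ(v)H, \qquad (\sZ(v),\sX(w)) = (-1)^{\langle v,w\rangle}, \\
\sZ(s_i v) = y_i\sZ(v)y_i^*, \qquad \sZ(\beta(v,w)) = \Sigma_3 \bigl( (T_\beta,\sX(v)), \Sigma_2\sX(w)\Sigma_2 \bigr) \Sigma_3.
\end{gathered}
\end{equation}
For the last identity, the first commutator replaces $a$ by $v$ in the exponent defining $T_\beta$, and the second replaces $b$ by $w$.

\begin{lemma} \label{lem: definability}
There is a single formula $\psi \geq 0$ with the following property. For every frame, using its marked unitaries as parameters, $\psi$ vanishes on $\sZ(V_n)$ and $\dist(a,\sZ(V_n)) \leq 4\psi(a)^{1/2}$ for all $a \in (M)_1$.
\end{lemma}

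\begin{proof}
Let $\partial(b)$ be the maximum of $\norm{[b,y]}_2$ over $y \in \{y_1,y_2,y_3,\sZ(e),H\}$. The $y_i$ and the $\sZ(v)$ define a representation of $W \rtimes G_0$ in $Q$. Apply \eqref{eq: relative T} to its conjugation action on $L^2(M)$. This gives $\norm{[b,\sZ(v)]}_2 \leq 2\kappa\partial(b)$, and hence $\norm{[b,\sX(v)]}_2 \leq (2\kappa+2)\partial(b)$. By averaging, $\dist(b,Q' \cap M) \leq (4\kappa+2)\partial(b)$. Therefore
\[
\psi_1(a) = \sup_{b \in (M)_1} \bigl( \norm{[a,b]}_2 - (8\kappa+4)\partial(b) \bigr)
\]
vanishes on $(Q)_1$. Averaging over $U(Q' \cap M)$ shows that $\norm{a - \E_Q(a)}_2 \leq \psi_1(a)$, since $(Q' \cap M)' \cap M = Q$.

Next let
\[
\psi_2(a) = \bigl| 1 - \tau\bigl( (a\Sigma_2 a\Sigma_2)^* \, C\Sigma_2 a\Sigma_2 C \bigr) \bigr|,
\]
which is $3$-Lipschitz on the unit ball. We have $C(1 \otimes \sX(v)\sZ(w))C = \sZ(w) \otimes \sX(v)\sZ(w)$. So for $a_0 = \sum c_{v,w}\sX(v)\sZ(w) \in (Q)_1$,
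\[
\psi_2(a_0) = \Bigl| 1 - \sum_{v,w} |c_{v,w}|^2 \, \overline{c_{0,w}} \Bigr|.
\]
Thus $\psi = \psi_1 + \psi_2$ vanishes on $\sZ(V_n)$.

Given $a \in (M)_1$, put $a_0 = \E_Q(a)$, so that $\psi_2(a_0) \leq 3\psi(a)$. The required estimate is trivial if $3\psi(a) \geq 1$. Otherwise, since $\sum |c_{v,w}|^2 \leq 1$, some $w$ satisfies $\re \tau(a\sZ(w)) = \re c_{0,w} \geq 1 - 3\psi(a)$. Then $\norm{a - \sZ(w)}_2^2 \leq 6\psi(a)$.
\end{proof}

\begin{prop} \label{prop: frames}
Let $N$ be a $\cC$-factor, and let $\theta: M^{\cU} \to N^{\cU}$ be an isomorphism. Fix frames of sizes $n_j$ in $M$, and let $\sZ: \prod_{\cU} V_{n_j} \to M^{\cU}$ be the associated internal map. Then there are integers $d_j$ and a bijection
\[
\sigma_0: \prod\nolimits_{\cU} \F_2^{2n_j} \to \prod\nolimits_{\cU} \F_2^{d_j}
\]
that preserves addition, the pairing, and the three products, and such that $\theta \circ \sZ \circ \sigma_0^{-1}$ is internal.
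\end{prop}

\begin{proof}
By Lemma \ref{lem: definability} and {\L}o{\'s}'s theorem, the range of $\sZ$ satisfies the hypotheses of Lemma \ref{lem: internal} (2). So does its image under $\theta$, with the images of the marked unitaries as parameters. We identify this image with $\prod_{\cU} V_j'$ for countable $1$-separated sets $V_j' \subseteq (N)_1$.

Choose representatives for the images of the marked unitaries. Define operations on $V_j'$ by evaluating the expressions in \eqref{eq: operations} and taking the point of $V_j'$ within $1/4$ of the result. Define the constant $e$ in the same way, and define the pairing by taking the nearest sign. By uniformity, these definitions make sense for almost every $j$. Then $\theta$ induces an isomorphism of first-order structures $\prod_{\cU} V_{n_j} \to \prod_{\cU} V_j'$. In particular, any sentence true in all the $V_n$ holds in $V_j'$ for almost every $j$.

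We claim that $V_j'$ is finite for almost every $j$. We use the following first-order properties of the $V_n$.
\begin{itemize}
\item Addition and $\beta_\wedge$ form a Boolean ring, the pairing is bilinear, and the atoms are orthonormal.
\item The maps $s_1$ and $s_2$ are Boolean automorphisms, $s_2^2$ is the identity, and $e$ is an atom.
\item There is $r \geq e$ such that $s_2 r = 1+r$ and $s_3 v = v + s_2\beta_\wedge(v,1+r)$ for all $v$. The map $s_1$ fixes everything below $1+r$, and its fixed points below $r$ are exactly $0$ and $r$.
\end{itemize}
Suppose that the $s_1$-orbit of $e$ in $V_j'$ is finite. Then its union is $r$, so $1 = r + s_2 r$ is a finite union of atoms and $V_j'$ is finite. If the orbit is infinite, then the atoms $s_1^a e$ and $s_2 s_1^a e$, $a \in \Z$, are distinct. They give an embedding $W \to V_j'$ that preserves addition, the pairing, $e$, and the $s_i$. If this happened for almost every $j$, these embeddings would define an internal map $z$ as in Proposition \ref{prop: no Pauli}, with the unitaries $\theta(y_i)$, $h = \theta(H)$, and $f = \theta(\Sigma_2)$. This is impossible, and the claim follows.

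Among finite structures, a single sentence characterizes the $\F_2^d$ with their addition, pairing, and three products. In addition to the first property above, it says that $\beta_+$ and $\beta_\times$ are bilinear and send pairs of atoms to atoms or zero, that $\beta_+$ induces a linear order on the atoms, and that the recursion equations for truncated addition and multiplication hold along this order. Hence $V_j' \cong \F_2^{d_j}$ for almost every $j$.
\end{proof}

\subsection{Proof of Theorem \ref{introthm: arithmetic}}

\begin{proof}
For a family of frames, restrict $\sigma_0$ to the atoms. This gives a bijection $[0,2n) \to [0,d)$ between initial segments of $\ns{\N}$, still denoted by $\sigma_0$. It preserves truncated addition and multiplication, and hence the order. The Boolean isomorphism sends each internal subset of $[0,2n)$ to its pointwise image.

We show that $\sigma_0(i)$ does not depend on the frames. Given unital embeddings $B(\ell^2\F_2^{i_j}) \to M$, call $\{[\sZ(v_j)]: v_j \in \F_2^{i_j}\}$ a \emph{Pauli set of rank $i$}. Any two Pauli sets of the same rank are unitarily conjugate. The rank is also determined by the set. Indeed, if two Pauli sets coincide, then by uniformity their coordinate sets are within Hausdorff distance $1/2$ for almost every $j$. These sets are $\sqrt{2}$-separated, so they have the same cardinality.

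For $i < 2n$, the $\sZ(v)$ with $v$ supported in $[0,i)$ form a Pauli set of rank $i$. By Proposition \ref{prop: frames}, the images of the corresponding operators $\pm\sZ(v)\sX(w)$ form an internal representation of the Pauli group of rank $\sigma_0(i)$. Lift it by Lemma \ref{lem: lifting} (2). On the corner of vanishing trace where the central element $-1$ acts as $1$, replace the lift by a representation in which it acts as $-1$. The lifts now extend to unital embeddings of matrix algebras. Thus $\theta$ takes one, and therefore every, Pauli set of rank $i$ to a Pauli set of rank $\sigma_0(i)$.

This description of $\sigma_0(i)$ makes no reference to the frames. Since frames exist in all sizes, the maps $\sigma_0$ combine into a homomorphism $\sigma: \ns{\N} \to \ns{\N}$. As $M$ is also a $\cC$-factor, we can apply the same construction to $\theta^{-1}$. The description by Pauli sets shows that the resulting map is inverse to $\sigma$.

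Finally, let $p$ be an internal partition of unity of size $k$. Choose frames of sizes $n_j = k_j$ that commute with the $p_{j,i}$, by taking the direct sum of frames in the nonzero corners $p_{j,i}Mp_{j,i}$. Let $L = [\sum_{i < k_j} p_{j,i}\sX(e_i)]$. If $v$ is the indicator of an internal set $S \subseteq [0,k)$, then
\[
L\sZ(v)L\sZ(v) = 1 - 2p(S).
\]
Apply $\theta$ and Proposition \ref{prop: frames}. We see that $S' \mapsto \theta(p(\sigma^{-1}S'))$ is an internal Boolean homomorphism on the algebra of internal subsets of $[0,\sigma(k))$. Its lift from Lemma \ref{lem: lifting} (3) is the required partition $p'$.
\end{proof}

\section{Rigidity for elementary equivalence} \label{sec: rigidity}

Throughout this section, $\Gamma \curvearrowright (X,\mu)$, $\cR$, and $\cS$ are as in Theorem \ref{introthm: main}. The relation $\cS$ lives on $(Y,\lambda)$. We put $A = L^\infty(X) \subseteq M = L(\cR)$ and $B = L^\infty(Y) \subseteq N = L(\cS)$. Fix an isomorphism $\theta: M^{\cU} \to N^{\cU}$, and let $\sigma$ be given by Theorem \ref{introthm: arithmetic}.

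\subsection{Transporting the action}

Let $F$ be the free group on the symbols $\gamma_i$. Let $\cB$ be the free Boolean algebra on the symbols $gE_i$, for $g \in F$ and $i \in \N$, with its natural $F$-action. We may take $X$ to be the Stone space of $\cB$, with $\cR$ generated by the action of $F$. We write $\iota: \cB \to \Proj(A)$ for the canonical homomorphism and $u_g \in M$ for the canonical unitaries, and use the same notation for their ultrapowers. Since $\iota(\cB)$ is dense in $\Proj(A)$, we have $\iota(\ns{\cB}) = \Proj(A^{\cU})$.

Let $\cB_n$ be the finite subalgebra generated by the $gE_i$ with $i \leq n$ and $g$ a word of length at most $n$ in $\gamma_0^{\pm 1},\dots,\gamma_n^{\pm 1}$. Thus $\gamma_i\cB_n \subseteq \cB_{n+1}$ for $i \leq n$.

Identify $F$ and $\cB$ computably with $\N$, so that $\sigma$ acts on $\ns{F}$ and $\ns{\cB}$. It fixes standard elements, and by {\L}o{\'s}'s theorem it preserves the ultrapower of every arithmetical relation. In particular it preserves the Boolean operations, the action of $F$, the filtration $(\cB_n)$, and the relation $\mu(E) < q$. Define a Boolean homomorphism
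\[
\Theta = \theta \circ \iota \circ \sigma^{-1}: \ns{\cB} \to \Proj(N^{\cU}).
\]
Its range is $\Proj(\theta(A^{\cU}))$. For all $E = (E_j) \in \ns{\cB}$ and $g \in \ns{F}$,
\begin{equation} \label{eq: Theta}
\tau(\Theta(E)) = \lim_j \mu(E_j), \qquad \theta(u_{\sigma^{-1}g}) \, \Theta(E) \, \theta(u_{\sigma^{-1}g})^* = \Theta(gE).
\end{equation}
Enumerate the atoms of the algebras $\cB_n$ computably, and apply Theorem \ref{introthm: arithmetic} to their images under $\iota$. This shows that
\begin{equation} \label{eq: locally internal}
\text{for every } n \in \ns{\N}, \text{ the restriction of } \Theta \text{ to } \prod\nolimits_{\cU} \cB_{n_j} \text{ lifts to Boolean homomorphisms.}
\end{equation}
Rigidity will allow us to remove the bound $n$.

\begin{prop} \label{prop: global}
The map $\Theta$ lifts to Boolean homomorphisms $\rho_j: \cB \to \Proj(N)$.
\end{prop}

We use Ioana's characterization of rigidity \cite[Theorem 4.4]{Ioa10}, in the form given in \cite[Proposition 1]{IS13}. Let $\nu_k$ be probability measures on $X \times X$ with both marginals equal to $\mu$. Suppose that $\nu_k(E \times E') \to \mu(E \cap E')$ for all Borel sets $E, E'$, and that $\norm{(\gamma \times \gamma)_*\nu_k - \nu_k} \to 0$ for each $\gamma \in \Gamma$. Then rigidity says that $\nu_k(\Delta) \to 1$, where $\Delta$ is the diagonal.

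To make this quantitative, call a probability measure $\nu$ on $X \times X$ \emph{$k$-good} if
\begin{enumerate}[(a)]
\item both marginals are within $1/k$ of $\mu$ in norm;
\item for $i \leq k$, the measure $E \times E' \mapsto \nu(\gamma_i E \times \gamma_i E')$ is within $1/k$ of $\nu$ in norm;
\item $\nu(E \times E^c) \leq 1/k$ for $E \in \cB_k$.
\end{enumerate}
For $n \geq k$, call it \emph{$k$-good to depth $n$} if these conditions hold with the norms computed on $\cB_n$ and on $\cB_n \otimes \cB_n$. This depends only on the restriction of $\nu$ to $\cB_{n+1} \otimes \cB_{n+1}$.

\begin{lemma} \label{lem: good}
For every $\eta > 0$, there is $k$ such that each $k$-good measure satisfies $\nu(\Delta) > 1 - \eta$. For this $k$ and every $m$, there is $n(m) \geq \max(m,k)$ such that each measure that is $k$-good to depth $n(m)$ satisfies $\nu(E \times E^c) \leq \eta$ for all $E \in \cB_m$.
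\end{lemma}

\begin{proof}
Suppose that $\nu_k$ is $k$-good for each $k$. Remove mass at most $2/k$ so that both marginals are dominated by $\mu$, and add the suitably normalized product of the two deficits. The new measures have marginals $\mu$ and are within $4/k$ of the old ones. By (b), (c), and the density of $\cB$ in the measure algebra, they satisfy the hypotheses of Ioana's criterion. Hence $\nu_k(\Delta) \to 1$, which proves the first assertion.

If the second assertion failed, one fixed $E \in \cB_m$ would witness its failure at arbitrarily large depths. A weak-$*$ limit of the counterexamples would be $k$-good and would satisfy $\nu(E \times E^c) \geq \eta$, because all the sets involved are clopen. This contradicts the first assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: global}]
Fix $\eta > 0$, and take $k$ and $n(m)$ from Lemma \ref{lem: good}. Choose unitary representatives $u_{i,j}$ of $\theta(u_{\gamma_i})$ for $i \leq k$, and representatives $b_j(E)$ of $\Theta(E)$ for $E \in \cB_k$. Let $\delta > 0$. A \emph{chart of depth $n \geq k$ at $j$} is a Boolean homomorphism $\rho: \cB_{n+1} \to \Proj(N)$ such that
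\begin{align*}
|\tau(\rho(E)) - \mu(E)| &\leq \delta && (E \in \cB_n), \\
\norm{u_{i,j}\rho(E)u_{i,j}^* - \rho(\gamma_i E)}_2 &\leq \delta && (E \in \cB_n,\ i \leq k), \\
\norm{\rho(E) - b_j(E)}_2 &\leq \delta && (E \in \cB_k).
\end{align*}
A chart restricts to a chart of any smaller depth.

Given two charts $\rho, \rho'$ of depth $n$ at $j$, put $\nu(E \times E') = \tau(\rho(E)\rho'(E'))$ and extend $\nu$ arbitrarily to $X \times X$. Then
\[
\norm{\rho(E) - \rho'(E)}_2^2 = \nu(E \times E^c) + \nu(E^c \times E).
\]
By Lemma \ref{lem: coupling} with $\phi$ the identity, we can fix $\delta$, depending only on $k$, so that $\nu$ is $k$-good to depth $n$. Consequently, any two charts of depth at least $n(m)$ at the same $j$ satisfy
\begin{equation} \label{eq: charts agree}
\norm{\rho(E) - \rho'(E)}_2 \leq \sqrt{2\eta} \qquad (E \in \cB_m).
\end{equation}

For any family of integers $n_j \geq k$, statement \eqref{eq: locally internal} gives a lift of $\Theta$ on $\prod_{\cU} \cB_{n_j+1}$. By \eqref{eq: Theta} and uniformity, its $j$th coordinate is a chart of depth $n_j$ for almost every $j$. It follows that, for almost every $j$, there are charts of \emph{every} depth at $j$. Otherwise we could choose each $n_j$ to be a depth at which there is none. For such $j$, let $\Phi_j: \cB \to (N)_1$ be a pointwise ultraweak cluster point of a sequence of charts whose depths tend to infinity.

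Now let $E \in \ns{\cB}$. Choose $m_j$ with $E_j \in \cB_{m_j}$, and use the lift just described with $n_j = n(m_j)$. By \eqref{eq: charts agree} and lower semicontinuity of the $2$-norm,
\[
\norm{\Theta(E) - [\Phi_j(E_j)]}_2 \leq \sqrt{2\eta}.
\]
The maps $\Phi_j$ do not depend on $E$. Hence $\Theta$ is a uniform limit of internal maps, and Lemmas \ref{lem: internal} (1) and \ref{lem: lifting} (3) finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{introthm: Cartan}} \label{subsec: Cartan}

\begin{proof}
Choose maximal abelian subalgebras $D_j \subseteq N$ containing $\rho_j(\cB)$. The abelian algebra $\prod_{\cU} D_j$ contains the maximal abelian algebra $\theta(A^{\cU})$, so the two are equal.

For each $j$, take a maximal family of nonzero partial isometries $v$ with pairwise orthogonal initial projections in $D_j$, with $vv^* \in B$, and with $vD_jv^* = Bvv^*$. Projections in $B$ of equal trace are conjugate under $\cN_N(B)$. So we can arrange that the final projections are also orthogonal. Extend the sum of the family to a unitary $w_j$, and let $1 - r_j$ be the sum of the initial projections. Then $w_j$ conjugates $D_j(1-r_j)$ onto a corner of $B$. It suffices to prove that $\tau(r_j) \to 0$, and we may assume that $r_j \neq 0$ for every $j$.

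By maximality and Fact \ref{fact: background} (2), $D_jr_j \not\prec B$. On the other hand, $D_jq \prec B$ for each nonzero projection $q \in D_j(1-r_j)$. These two properties determine $r_j$, so $r_j$ commutes with $\cN_N(D_j)$. By Fact \ref{fact: background} (4), the elements $\theta(u_{\gamma_i})$ and $\Theta(E)$, for $i \in \N$ and $E \in \cB$, therefore have representatives in
\[
\cN_{r_jNr_j}(D_jr_j)'' \oplus (1-r_j)N(1-r_j).
\]
Enumerate these countably many elements. Apply Lemma \ref{lem: deformation} to the representatives of the first $\lfloor 1/\epsilon_j \rfloor$ of them, with tolerance $\epsilon_j$. We obtain Markov maps $\phi_j$ whose ultraproduct $\phi$ fixes all these elements, and unitaries $a_j \in U(D_jr_j)$ with $\norm{\phi_j(a_j)}_2 \leq \epsilon_j$.

Define $\nu_j(E \times E') = \tau(\phi_j(\rho_j(E))\rho_j(E'))$. By \eqref{eq: Theta}, uniformity, and Lemma \ref{lem: coupling}, for each fixed $k$ this measure is $k$-good for almost every $j$. Lemma \ref{lem: good} gives $\nu_j(\Delta) \to 1$. For every $E \in \cB$,
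\[
\norm{\phi_j(\rho_j(E)) - \rho_j(E)}_2^2 \leq 2\nu_j(E \times E^c) \leq 2(1 - \nu_j(\Delta)).
\]
Thus $\phi$ fixes the range of $\Theta$, and hence all of $\prod_{\cU} D_j$. In particular $[a_j] = \phi([a_j]) = 0$. This means that $\tau(r_j) \to 0$.
\end{proof}

\subsection{Proof of Theorem \ref{introthm: main}}

We need two measure-theoretic observations. First, let $f$ and $g$ be Borel maps from a probability space $(\Omega,P)$ to a standard Borel space. Then
\begin{equation} \label{eq: disagreement}
P(f \neq g) \leq 2\sup_E P(f^{-1}E \,\triangle\, g^{-1}E),
\end{equation}
where $E$ ranges over any countable Boolean algebra of Borel sets that separates points. Indeed, a random union of atoms of a finite subalgebra separates two given atoms with probability $1/2$. The second observation is a form of a result of Ioana, Kechris, and Tsankov \cite{IKT09}, and we include its short proof.

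\begin{lemma} \label{lem: subrelation}
Let $\cT \subseteq \cT'$ be countable measure-preserving equivalence relations on $(\Omega,P)$, and let $G \leq [\cT']$ generate $\cT'$. If $P\{y: (gy,y) \in \cT\} \geq 1 - \epsilon$ for every $g \in G$, then $\cT$ and $\cT'$ have the same restriction to a set of measure at least $1 - 2\epsilon$.
\end{lemma}

\begin{proof}
The group $G$ acts unitarily on $\int^{\oplus} \ell^2([y]_{\cT'}/\cT)\,dP(y)$ by moving the base point $y$. Let $\delta$ be the field of point masses at $[y]_{\cT}$. Then $\langle g\delta,\delta\rangle \geq 1 - \epsilon$ for all $g$. The element $\xi$ of least norm in the closed convex hull of $G\delta$ is invariant. So, off a null set, $\xi_y$ depends only on $[y]_{\cT'}$, and it is nonnegative with total mass at most $1$. Since $\langle\xi,\delta\rangle \geq 1 - \epsilon$, the set $\{y: \xi_y([y]_{\cT}) > 1/2\}$ has measure at least $1 - 2\epsilon$. It meets at most one $\cT$-class in each $\cT'$-class.
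\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm: main}]
Suppose that $M \equiv N$, and choose $\cU$ and $\theta$ by the Keisler--Shelah theorem. Conjugating by $[w_j]$, we may assume that $\theta(A^{\cU}) = B^{\cU}$ and that $\rho_j(\cB)(1-r_j) \subseteq B$. On the corner $r_j$, replace $\rho_j$ by evaluation at a point of $X$. Now $\rho_j$ takes values in $B$. Hence there are Borel maps $f_j: Y \to X$ such that $\rho_j(E)$ is the indicator of $f_j^{-1}E$. We show that $f_j$ is an orbit equivalence between sets whose measures tend to $1$.

\emph{Step 1: $f_j$ is nearly an isomorphism of measure spaces.} By \eqref{eq: Theta} and uniformity, $\norm{(f_j)_*\lambda - \mu} \to 0$. Since $\Theta$ maps onto $\Proj(B^{\cU})$, we also have
\[
\sup_{Z \subseteq Y} \inf_{E \in \cB} \lambda(Z \,\triangle\, f_j^{-1}E) \longrightarrow 0.
\]
Let $(\lambda_x)$ be the disintegration of $\lambda$ over $f_j$. Apply \eqref{eq: disagreement} to the two coordinate maps on $Y \times Y$, equipped with $\int \lambda_x \times \lambda_x \, d((f_j)_*\lambda)(x)$. These maps have the same composition with $f_j$, so we obtain $\int \lambda_{f_j(y)}(\{y\})\,d\lambda(y) \to 1$. Therefore the set $Y_j = \{y: \lambda_{f_j(y)}(\{y\}) > 1/2\}$ has measure tending to $1$, and $f_j$ is injective on it. By the Lebesgue decomposition, we can shrink $Y_j$ so that $f_j: Y_j \to X_j := f_j(Y_j)$ preserves the measure class, while still $\lambda(Y_j) \to 1$ and $\mu(X_j) \to 1$.

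\emph{Step 2: $f_j$ nearly maps $\cS$ into $\cR$.} A \emph{code} $c$ consists of a finite partition $C_1,\dots,C_l \in \cB$ of $X$ and words $g_1,\dots,g_l \in F$. It defines the map $c: X \to X$ that equals $g_i$ on $C_i$. The set $c^{-1}E = \bigcup_i (C_i \cap g_i^{-1}E)$ is a computable function of $c$ and $E \in \cB$. Every element of $[\cR]$ agrees with a code outside a set of arbitrarily small measure.

Let $\psi_j \in [\cS]$ be arbitrary, and let $v \in N^{\cU}$ be the unitary that these transformations define. Then $u = \theta^{-1}(v)$ normalizes $A^{\cU}$. By Fact \ref{fact: background} (4), it has representatives in $\cN_M(A)$. Hence there is a family of codes $c$ with $u^*\iota(E)u = \iota(c^{-1}E)$ for every $E \in \ns{\cB}$. Put $c' = \sigma(c)$. Applying $\theta$ gives
\[
v^*\Theta(E)v = \Theta((c')^{-1}E) \qquad (E \in \ns{\cB}).
\]
By uniformity and \eqref{eq: disagreement}, $f_j \circ \psi_j = c_j' \circ f_j$ on sets of measure tending to $1$. Since the $\psi_j$ were arbitrary,
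\[
\inf_{\psi \in [\cS]} \lambda\{y: (f_j(\psi y),f_j(y)) \in \cR\} \longrightarrow 1.
\]
Apply Lemma \ref{lem: subrelation} to $\cS \cap (f_j \times f_j)^{-1}\cR \subseteq \cS$. We obtain sets $Y_j'$ with $\lambda(Y_j') \to 1$ such that $f_j$ maps $\cS|_{Y_j'}$ into $\cR$.

\emph{Step 3: the reverse inclusion.} Let $g = (g_j) \in \ns{F}$. The unitary $\theta(u_{\sigma^{-1}g})$ normalizes $B^{\cU}$, so its action on $B^{\cU}$ is given by some $\psi_j \in [\cS]$. By \eqref{eq: Theta} and \eqref{eq: disagreement}, $f_j \circ \psi_j = g_j \circ f_j$ on sets of measure tending to $1$.

Let $\cT_j \subseteq \cR$ be the intersection of $\cR$ with the image of $\cS|_{Y_j}$, extended by equality outside $X_j$. Since the $g_j$ were arbitrary, Step 1 gives
\[
\inf_{g \in F} \mu\{x: (gx,x) \in \cT_j\} \longrightarrow 1.
\]
By Lemma \ref{lem: subrelation}, $\cR$ and $\cT_j$ agree on sets $X_j'$ with $\mu(X_j') \to 1$.

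\emph{Step 4: conclusion.} Put $Z_j = Y_j \cap Y_j' \cap f_j^{-1}X_j'$. Both $\lambda(Z_j)$ and $\mu(f_j(Z_j))$ tend to $1$. The map $f_j$ is a measure class preserving isomorphism from $\cS|_{Z_j}$ onto $\cR|_{f_j(Z_j)}$. Both relations preserve their measures and are ergodic, so the Radon--Nikodym derivative is constant. Therefore, for almost every $j$,
\[
\cS \cong \cR^{t_j}, \qquad t_j = \mu(f_j(Z_j))/\lambda(Z_j) \longrightarrow 1.
\]
Let $t$ be one of these numbers. Then $t/t_j \in \cF(\cR)$ for almost every $j$, so $t$ lies in the closure of $\cF(\cR)$.

Conversely, $\{t: M^t \equiv M\}$ is a closed subgroup of $(0,\infty)$ \cite{GH17}, and it contains $\cF(\cR)$. This proves the first assertion of the theorem. For the second, Gaboriau \cite{Gab02} showed that $\beta_n^{(2)}(\cR^t) = \beta_n^{(2)}(\Gamma)/t$. Thus $\cF(\cR) = \{1\}$ if some $\beta_n^{(2)}(\Gamma)$ is finite and nonzero.
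\end{proof}

\begin{rmk} \label{rmk: hypotheses}
Some descriptive hypothesis on $\cR$ is needed. Fix an embedding $F_2 \leq \SL_2(\Z)$, and let $\cR_0$ be the resulting orbit relation on $\T^2$. For a measure-preserving transformation $T$, let $\cR_T$ be generated by $\cR_0$ and $T$. T\"ornquist \cite{Tor06} showed that the resulting action of $F_3$ is free for generic $T$, and that each orbit equivalence class in this family is meager. These actions are rigid because they extend a rigid action. The Borel map $T \mapsto \Th(L(\cR_T))$ is invariant under translation by the dense subgroup $[\cR_0]$. By the topological zero-one law, it is constant on a comeager set. So there are rigid free ergodic actions of $F_3$ that have elementarily equivalent crossed products and are not orbit equivalent.

We do not know whether Theorem \ref{introthm: Cartan}, or the invariance of $\ell^2$-Betti numbers, holds for rigid actions that are not arithmetical. We also do not know whether $\cS$ can be an arbitrary ergodic relation in Theorem \ref{introthm: main}.
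\end{rmk}

\section{Toral actions and direct integrals} \label{sec: examples}

Let $\Gamma \leq \GL_d(\Z)$ be finitely generated, and let it act on the dual torus $\T^d$. Then $L^\infty(\T^d) \rtimes \Gamma = L(\Z^d \rtimes \Gamma)$. The action is free, since the fixed points of a nontrivial automorphism form a proper closed subgroup. It is ergodic if every nonzero orbit in $\Z^d$ is infinite. It is rigid if $(\Z^d \rtimes \Gamma,\Z^d)$ has relative property (T) \cite[Proposition 5.1]{Pop06a}. Finally, it is arithmetical. Indeed, let the $E_i$ enumerate the boxes with rational vertices. A finite intersection of their translates is a finite union of rational polytopes, whose volume can be computed.

\begin{proof}[Proof of Corollary \ref{introcol: SL2}]
The groups $\Gamma$ and $\Lambda$ are finitely generated, virtually free, and nonamenable. They therefore lie in $\cC$ and have finite nonzero first $\ell^2$-Betti number. Stabilizers of nonzero vectors of $\Z^2$ are cyclic, so both toral actions are ergodic. By Burger's theorem \cite{Bur91}, the pair $(\Z^2 \rtimes \Gamma,\Z^2)$ has relative property (T). Apply Theorem \ref{introthm: main}, with $\cS$ the amplification by $t$ of the orbit relation of $\Lambda$. The formula for the Betti numbers follows from \cite{Gab02}.
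\end{proof}

\begin{proof}[Proof of Corollary \ref{introcol: conjugacy}]
Neither $\Gamma_i$ contains $-1$, so $\Gamma$ acts faithfully on $\Z^2 \otimes \Z^2$. As a $\Gamma_i$-module, this group is $\Z^2 \oplus \Z^2$. Hence each $\Gamma_i$ acts ergodically on $\T^4$. The action is rigid by Burger's theorem applied to the two summands. The group $\Gamma$ has the Haagerup property, and $\beta_2^{(2)}(\Gamma) = \beta_1^{(2)}(\Gamma_1)\beta_1^{(2)}(\Gamma_2)$ is finite and nonzero. By Theorem \ref{introthm: main}, the two actions are orbit equivalent.

Now apply \cite[Theorems 1.6 and 1.10]{MS06}. For a free action of a product of two nonabelian free groups in which both factors act ergodically, these theorems say that an orbit equivalent free action is conjugate to it, provided that the second action is mildly mixing or is an action of the same group.
\end{proof}

We end by returning to algebras with nontrivial center. Combined with the disintegration theorem of \cite{GJ24}, our results classify an explicit family of direct integrals up to elementary equivalence.

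\begin{prop}
Let $M = L(\Z^2 \rtimes \SL_2(\Z))$. For a Borel probability measure $m$ on $(0,\infty)$, let $M_m = \int^{\oplus} M^t \, dm(t)$, with its canonical trace. Then $M_m \equiv M_{m'}$ if and only if $m = m'$.
\end{prop}

\begin{proof}
Gao and Jekel showed that the theory of a direct integral of separable tracial factors determines the distribution of the theories of its fibers \cite[Lemma 4.2 and Corollary 4.4]{GJ24}. For $M_m$, this distribution is the image of $m$ under the Borel map $t \mapsto \Th(M^t)$. That map is injective. Indeed, amplification commutes with ultrapowers, so $M^s \equiv M^t$ implies $M \equiv M^{t/s}$, and then $s = t$ by Corollary \ref{introcol: SL2}. Hence the distribution determines $m$.
\end{proof}

\end{document}
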